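\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\dist}{dist}

\title[Hyperbolic maximizing measures are generically periodic]
{Hyperbolic maximizing measures of generic potentials are supported on a periodic orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold and $f:M\to M$ any map of class $C^{1+a}$, $a>0$, invertible or not. We prove that the maximizing measure of a generic H\"older, Lipschitz or $C^1$ potential either has a zero Lyapunov exponent or is supported on a hyperbolic periodic orbit, which is then the unique maximizer for all nearby potentials. This extends to arbitrary smooth dynamics the periodic optimization theorems of Contreras and of Huang, Lian, Ma, Xu and Zhang for uniformly hyperbolic maps. In particular, for every $C^{1+a}$ surface diffeomorphism, the maximizing measure of a generic potential has zero entropy.
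\end{abstract}

\maketitle

\section{Introduction}

\emph{Ergodic optimization} asks how large the time average of an observable can be, and which orbits achieve the largest value. The data are a continuous map $f$ of a compact space and a continuous potential $\phi$. An $f$-invariant probability measure is called \emph{maximizing} if no other one gives $\phi$ a larger integral. Such measures always exist. Surveys of the subject can be found in \cite{Jen06, Jen19, Bochi}.

The central question is whether maximizing measures are typically supported on periodic orbits. Hunt and Ott \cite{HO} conjectured that this is so for chaotic systems, and Yuan and Hunt \cite{YH} stated a topological version for expanding maps and Axiom A diffeomorphisms. In Bochi's formulation \cite{Bochi}, the expectation is that for chaotic dynamics and a typical regular potential the maximizing measure has low complexity: it should have zero entropy or, better, be periodic.

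One approach fixes the dynamics and varies the potential. For expanding systems and Lipschitz potentials, Morris \cite{Morris} obtained generic zero entropy and Contreras \cite{Contreras} obtained generic periodicity. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} extended this to uniformly hyperbolic maps and to $C^1$ potentials. There are now results for expanding Thurston maps \cite{LZ}, for large classes of subshifts \cite{HJXZ1}, for smoother potentials over expanding circle maps \cite{GSZ}, and for prevalent Lipschitz potentials over subshifts of finite type \cite{HKL}. There are also beta-shifts for which typical periodicity fails \cite{HJXZ2}. Each of the positive results assumes a global expanding, hyperbolic or symbolic structure. We know of none that applies to a general smooth map, or even to a general surface diffeomorphism.

A second approach lets the dynamics vary. Batista, Gonschorowski and Tal \cite{BGT} proved that, for a fixed continuous potential on a compact manifold, a $C^0$ dense set of endomorphisms has a periodic maximizing measure. Their theorem needs no hyperbolicity, but the perturbations are small only in the $C^0$ topology, and the corresponding set of homeomorphisms is meager \cite{AT}. In smooth topologies, joint results in the map and the potential have been obtained for stably hyperbolic systems \cite{HHJL}.

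Here we treat all smooth maps at once, and show that zero Lyapunov exponents are the only obstruction to generic periodic optimization.

\begin{thm}\label{main}
Let $M$ be a closed manifold and let $f:M\to M$ be of class $C^{1+a}$, $0<a\le 1$. Let $\B$ be the space of $\alpha$-H\"older functions on $M$, where $0<\alpha\le1$, or the space $C^1(M)$. Then there is a residual set of $\phi\in\B$ for which one of the following holds:
\begin{itemize}
\item[(i)] there is a hyperbolic periodic orbit that supports the unique maximizing measure of every potential in a neighborhood of $\phi$;
\item[(ii)] every ergodic maximizing measure of $\phi$ has a zero Lyapunov exponent.
\end{itemize}
\end{thm}

The map $f$ may be non-invertible and may have critical points. An ergodic measure is \emph{hyperbolic} if none of its Lyapunov exponents is zero. The value $-\infty$ is allowed, and all exponents may have the same sign. Recall that a generic $\phi\in\B$ has only one maximizing measure \cite{Jen06}.

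Alternative (ii) cannot be dropped, even for maps of positive entropy: the product of an Anosov diffeomorphism and an irrational rotation has no periodic orbits. We do not decide whether (ii) can be dropped for generic $f$, and we do not treat potentials in the $C^2$ topology. The theorem has the following consequences.

\begin{cor}\label{entropy}
Suppose that $f$ is a $C^{1+a}$ diffeomorphism of a closed surface, a $C^{1+a}$ map of the circle, or a rational map of the Riemann sphere. Then for generic $\phi\in\B$ every maximizing measure has zero entropy.
\end{cor}

\begin{cor}\label{allhyp}
If every ergodic measure of the $C^{1+a}$ map $f$ is hyperbolic, then {\rm(i)} holds on an open and dense subset of $\B$. If every non-periodic ergodic measure is hyperbolic, then a generic $\phi\in\B$ has a periodic maximizing measure.
\end{cor}

\begin{cor}\label{vary}
Let $r\in\{2,3,\dots,\infty\}$. A generic $\phi\in C^1(M)$ has the following property: for a generic $C^r$ self-map of $M$, and for a generic $C^r$ diffeomorphism, every hyperbolic ergodic maximizing measure of $\phi$ is periodic.
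\end{cor}

Theorem \ref{main} and Corollaries \ref{entropy} and \ref{allhyp} hold, with the same proofs, if one optimizes only over the measures carried by a compact invariant set that contains all periodic orbits lying near it. Corollary \ref{allhyp} then applies to the horseshoes with internal tangencies of \cite{CLR} and to the strongly regular H\'enon-like maps of \cite{Berger}, which are not uniformly hyperbolic.

The proofs in the uniformly hyperbolic case take a sub-action, find an almost optimal periodic orbit, and make it optimal by penalizing the distance to it, as in \cite{YH}. For a general map no sub-action is available, and we have no estimate for competing orbits that pass near tangencies or critical points. Our strategy avoids estimating these orbits. A Baire argument reduces the problem to an open set of potentials, each having a maximizing measure that lives mostly in one fixed Pesin block. Inside this open set we make infinitely many perturbations. After each penalty, the new maximizing measure supplies close returns to the block, and closing one of them gives the next periodic orbit. Either the period drops by a definite factor, or the orbit gets much closer to being optimal while the period hardly grows. The periods turn out to be bounded, and the limit orbit is maximizing for the limit potential.

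Several ingredients come from earlier work. The idea of trading close encounters of a periodic orbit with itself for a shorter orbit is taken from \cite{HLMXZ}. Lemma \ref{shadow} is a version of Katok's closing lemma \cite{Katok}. Proposition \ref{start} is a nonuniform counterpart of a theorem of Bressaud and Quas \cite{BQ}. Its proof uses a partition in the style of Ma\~n\'e \cite{Mane} and the region growing method of Leighton and Rao \cite{LR}.

Section 2 contains the notation, the estimates on Pesin blocks and the Baire reduction. In Section 3 we construct one perturbation, which leads to two cases, and then iterate it to prove the theorem and its corollaries.

\section{Preliminaries}

We embed $M$ in some $\R^d$ and use the Euclidean distance. Composing $f$ with the retraction of a tubular neighborhood onto $M$, we regard $f$ as a $C^{1+a}$ map from that neighborhood to $M$. Thus $Df$ is a $d\times d$ matrix, and the extra Lyapunov exponents are all $-\infty$. Let $K\ge2$ be a Lipschitz constant of $f$ on $M$. By induction on $m$, there is $K_1\ge1$ with
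$$|f^m(z')-f^m(z)-Df^m(z)(z'-z)|\le K_1^m|z'-z|^{1+a}\qquad(z,z'\in M,\ m\ge1).$$
Put $b=(1+\log K_1)/a$. If $|z'-z|\le e^{-bm}$, the right side is at most $e^{-m}|z'-z|$.

We write $|\phi|_\alpha$ for the H\"older constant and give $\B$ the norm $\|\phi\|=\sup|\phi|+|\phi|_\alpha$. For $\B=C^1(M)$ we take $\alpha=1$, which gives a norm equivalent to the usual one. Let $\Per\subset\B$ be the open set of potentials that satisfy (i).

Let $\hat M$ be the compact space of full orbits $x=(x_i)_{i\in\Z}$ of $f$, and let $\sigma$ be the shift. We identify each $f$-invariant probability measure with its unique $\sigma$-invariant lift. We put $S_m\phi(x)=\sum_{i=0}^{m-1}\phi(x_i)$, and denote by $\beta(\phi)$ the maximum of $\int\phi\,d\mu$ over invariant probability measures. The normalized restriction of a maximizing measure to an invariant set is again maximizing. The period of a periodic orbit $O$ always means its least period, and $\mu_O$ is the invariant measure on $O$. The \emph{defect} of $O$ is
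$$\Delta_\phi(O)=\beta(\phi)-\int\phi\,d\mu_O\ge0.$$

Let $0<\chi\le1$ and $\ell\ge1$. The \emph{block} $\Lambda_{\chi,\ell}$ is the set of $x\in\hat M$ admitting splittings $\R^d=E^s_i\oplus E^u_i$, $i\in\Z$, with projections $P^s_i,P^u_i$, such that $Df(x_i)$ maps $E^s_i$ into $E^s_{i+1}$, maps $E^u_i$ bijectively onto $E^u_{i+1}$, and the matrices
$$G^s(i,k)=Df^{i-k}(x_k)P^s_k\ \ (i\ge k),\qquad
G^u(i,k)=\big(Df^{k-i}(x_i)|_{E^u_i}\big)^{-1}P^u_k\ \ (i\le k)$$
satisfy
\begin{equation}\label{green}
\|G^{s}(i,k)\|,\ \|G^{u}(i,k)\|\le \ell\, e^{a\chi|k|/2}\,e^{-\chi|i-k|}.
\end{equation}

We use the Oseledets theorem for possibly singular matrices over an invertible base \cite{FLQ}, together with its tempered estimates \cite{DF}, in the following form. \emph{If $\mu$ is ergodic and hyperbolic, and $\chi$ is smaller than the modulus of each of its exponents, then $\mu(\Lambda_{\chi,\ell})\to1$ as $\ell\to\infty$.}

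\begin{lemma}\label{block}
Each block is compact. The splittings are determined by $x$, and on a block $E^s_0$ is a uniformly continuous function of $x_0$ alone. An ergodic measure that gives positive mass to a block is hyperbolic.
\end{lemma}

\begin{proof}
By \eqref{green}, vectors in $E^s_k$ decay exponentially in forward time, and all other vectors grow exponentially. This gives the last assertion, and shows that $E^s_k$ is determined by $x_k$. Likewise $E^u_k$ is the set of vectors that have a bounded backward orbit along $x$.

Given a convergent sequence in the block, we can pass to a subsequence along which all the matrices $P^s_i$ and $G^u(i,k)$ converge. The bounds \eqref{green} and the identities
$$P^s_{i+1}Df=Df\,P^s_i,\qquad Df^{k-i}G^u(i,k)=P^u_k,\qquad G^u(i,k)Df^{k-i}=P^u_i$$
pass to the limit. So the block is compact and, by uniqueness, $P^s_0$ is continuous on it. Since $E^s_0$ depends only on $x_0$, compactness gives uniform continuity in $x_0$.
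\end{proof}

In the next two lemmas the constants $n_*,\delta_*,C_*$ depend only on $f$ and on the block. We always take the integer $n_*$ so large that $\ell e^{-\chi n_*/4}\le1/4$.

\begin{lemma}\label{shadow}
There are $n_*,\delta_*,C_*>0$ with the following property. For $j\in\Z/k\Z$, let $m_j\ge n_*$ and $x^j,\sigma^{m_j}x^j\in\Lambda_{\chi,\ell}$, and suppose that $|x^j_{m_j}-x^{j+1}_0|\le\delta\le\delta_*$. Then there is a periodic orbit $O$, whose period divides $m=\sum_j m_j$, such that for all $\psi\in\B$
$$\Big|m\int\psi\,d\mu_O-\sum_jS_{m_j}\psi(x^j)\Big|\le C_*k\,|\psi|_\alpha\,\delta^\alpha.$$
\end{lemma}

\begin{proof}
We look for the orbit in the form $x^j_i+v^j_i$, $0\le i\le m_j$. Put $t_j(i)=\min(i,m_j-i)$ and $\|v\|=\max_{i,j}|v^j_i|e^{\chi t_j(i)/2}$. Both ends of the $j$-th segment are in the block and the splitting is unique, so along this segment
$$\|G^{s}(i,l)\|,\ \|G^{u}(i,l)\|\le\ell e^{a\chi t_j(l)/2}e^{-\chi|i-l|}.$$
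Let $R^j_l(v)=f(x^j_{l-1}+v^j_{l-1})-x^j_l-Df(x^j_{l-1})v^j_{l-1}$ and
$$N^j_i(v)=\sum_{l=1}^{i}G^s(i,l)R^j_l(v)-\sum_{l=i+1}^{m_j}G^u(i,l)R^j_l(v).$$
If $\|v\|,\|v'\|\le\eta$ with $\eta$ small, then $|R^j_l(v)-R^j_l(v')|\le C\eta^ae^{-(1+a)\chi t_j(l)/2}\|v-v'\|$. Since $|t_j(i)-t_j(l)|\le|i-l|$, summing over $l$ gives
\begin{equation}\label{contraction}
\|N(v)-N(v')\|\le C'\eta^a\|v-v'\|.
\end{equation}
Also $N(0)=0$. The points $x^j_i+v^j_i$ form an orbit segment if, for some $s^j\in E^s_0(x^j)$ and $u^j\in E^u_{m_j}(x^j)$,
\begin{equation}\label{fixed}
v^j_i=G^s(i,0)s^j+G^u(i,m_j)u^j+N^j_i(v).
\end{equation}
These segments join up if, for all $j$,
$$s^{j+1}-u^j+G^u(0,m_{j+1})u^{j+1}-G^s(m_j,0)s^j=x^j_{m_j}-x^{j+1}_0+N^j_{m_j}(v)-N^{j+1}_0(v).$$
For small $\delta_*$, Lemma \ref{block} shows that $E^s_0(x^{j+1})$ is close to $E^s_{m_j}(x^j)$. Hence $(s^{j+1},u^j)\mapsto s^{j+1}-u^j$ is an isomorphism onto $\R^d$, with inverse bounded by $2\ell$ in the maximum norm. The other two matrices on the left have norm at most $\ell e^{-\chi n_*}$. So for large $n_*$ the linear system is invertible, with inverse bounded by $4\ell$.

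We solve it for $(s^j,u^j)$ and substitute in \eqref{fixed}. By \eqref{contraction}, the right side of \eqref{fixed} is then a contraction of a ball $\|v\|\le C''\delta$, provided $\delta_*$ is small. The fixed point gives a periodic orbit, which lies in the image of $f$ and hence in $M$. Summing the bounds $|v^j_i|^\alpha\le(C''\delta)^\alpha e^{-\alpha\chi t_j(i)/2}$ finishes the proof.
\end{proof}

\begin{lemma}\label{expansive}
Let $x\in\Lambda_{\chi,\ell}$, $y\in\hat M$ and $v_i=y_i-x_i$. If $m,m'\ge n_*$, $|v_{-m}|\le e^{-bm}$ and $|v_0|\le e^{-bm'}$, then
$$|v_0|\le e^{-\chi m/4}|v_{-m}|+e^{-\chi m'/4}|v_{m'}|\le\tfrac14\big(|v_{-m}|+|v_{m'}|\big).$$
\end{lemma}

\begin{proof}
By the choice of $b$, we have $v_0=Df^m(x_{-m})v_{-m}+w$ and $v_{m'}=Df^{m'}(x_0)v_0+w'$, with $|w|\le e^{-m}|v_{-m}|$ and $|w'|\le|v_0|$. Therefore
$$P^s_0v_0=G^s(0,-m)v_{-m}+P^s_0w,\qquad P^u_0v_0=G^u(0,m')(v_{m'}-w').$$
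Now \eqref{green} gives $|v_0|\le2\ell e^{-\chi m/2}|v_{-m}|+\ell e^{-\chi m'/2}(|v_{m'}|+|v_0|)$. The lemma follows because $\ell e^{-\chi n_*/4}\le1/4$.
\end{proof}

The next lemma is a form of the locking property of periodic orbits; compare \cite{YH}.

\begin{lemma}\label{lock}
Let $O$ be a hyperbolic periodic orbit with $\Delta_\psi(O)=0$, and let $h\ge0$ be a smooth function whose zero set is $O$. Then $\psi-\eta h\in\Per$ for all $\eta>0$.
\end{lemma}

\begin{proof}
The periodic lifts of $O$ lie in some block. Let $U$ be an open neighborhood of $O$ so small that, whenever $y\in\hat M$ and $y_0,\dots,y_j\in U$, one of these lifts $x$ satisfies $|y_i-x_i|\le e^{-bn_*}$ for $0\le i\le j$. Repeated use of Lemma \ref{expansive} gives $|y_{in_*}-x_{in_*}|\le2^{-\min(i,\lfloor j/n_*\rfloor-i)}$. Hence $\sum_{i=0}^j|y_i-x_i|^\alpha$ is bounded independently of $y$ and $j$.

We cut long Birkhoff sums at the visits to $M\setminus U$ and integrate. This gives a constant $C$ such that, for all invariant $\nu$ and all $g\in\B$,
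$$\Big|\int g\,d\nu-\int g\,d\mu_O\Big|\le C|g|_\alpha\,\nu(M\setminus U).$$
In particular $\nu(M\setminus U)>0$ if $\nu\ne\mu_O$. So $\mu_O$ is the unique maximizing measure of $\psi-\eta h+g$ whenever $C|g|_\alpha<\eta\min_{M\setminus U}h$.
\end{proof}

We can now reduce Theorem \ref{maintheorem} to a local statement. For each $\chi$ define
\begin{equation}\label{constants}
D=2+\frac{20(b+2\log K)}{\chi},\qquad\theta=\frac1{2D},\qquad 4^{20\kappa}=(1+\theta)^{1/2}.
\end{equation}
Then $0<\kappa<1/100$. It is essential that $\kappa$ does not depend on $\ell$. Call a set \emph{admissible} if it has the form
$$\Lambda=\{x\in\Lambda_{\chi,\ell}:\ |x_m-x_0|\ge1/j\text{ for }0<m<n_*\},$$
where $1/\chi$, $\ell$ and $j$ are positive integers. When working with $\Lambda$ we decrease $\delta_*$ so that $\delta_*<1/j$. Let
$$Z_\Lambda=\{\psi\in\B:\ \nu(\Lambda)\ge1-\kappa\text{ for some maximizing measure $\nu$ of $\psi$}\}.$$
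This set is closed, because $\Lambda$ is compact and limits of maximizing measures are maximizing. For a hyperbolic periodic orbit $O$, let $Z_O$ be the closed set $\{\psi:\Delta_\psi(O)=0\}$.

There are countably many sets $Z_\Lambda$ and $Z_O$. Every potential that fails (ii) belongs to one of them, since a non-periodic ergodic measure gives no mass to periodic points. By Lemma \ref{lock}, each closed set $Z_O\setminus\Per$ has empty interior. So the theorem follows once we prove that
\begin{equation}\label{goal}
\text{every non-empty open subset of $Z_\Lambda$ meets $\Per$.}
\end{equation}
Here and below, open means open in $\B$. We need two ways of producing periodic orbits with small defect. The first one converts concentration of a maximizing measure into a short orbit.

\begin{lemma}\label{kac}
Let $\Lambda$ be admissible and let $\nu$ be a maximizing measure of $\psi\in\B$. Let $A\subset\Lambda$ satisfy $\nu(A)>0$, and suppose that $\{x_0:x\in A\}$ has diameter at most $\delta\le\delta_*$. Then there are an integer $1\le m\le(1+\kappa)/\nu(A)$ with $A\cap\sigma^{-m}A\neq\emptyset$, and a periodic orbit $O$ of period dividing $m$, such that
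$$\Delta_\psi(O)\le4\kappa^{-1}C_*|\psi|_\alpha\delta^\alpha.$$
\end{lemma}

\begin{proof}
Let $\tau$ be the first return time to $A$. Since $\Lambda$ is admissible, $\tau\ge n_*$. Put $w=S_\tau\psi-\tau\beta(\psi)$ and $c=C_*|\psi|_\alpha\delta^\alpha$. For almost every $x\in A$, Lemma \ref{shadow} with $k=1$ gives a periodic orbit $O_x$ with
$$0\le\tau(x)\Delta_\psi(O_x)\le c-w(x).$$
Kac's formula gives $\int_A\tau\,d\nu\le1$. It also gives $\int_Aw\,d\nu=0$, as this is the integral of $\psi-\beta(\psi)$ over the invariant set $\bigcup_i\sigma^iA$.

Apply Markov's inequality to the normalized measure on $A$. The set where $\tau>(1+\kappa)/\nu(A)$ has probability at most $1/(1+\kappa)\le1-\kappa/2$. The set where $c-w>4c/\kappa$ has probability at most $\kappa/4$. Take $x$ outside both sets, $m=\tau(x)$ and $O=O_x$.
\end{proof}

The second way uses many jumps, and rests on a fact about directed graphs. We write $H$ for Shannon entropy.

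\begin{lemma}\label{graph}
Let $V,V'$ be random variables with the same distribution $q$ on a countable set. Suppose that $H_0=\max(1,H(V))$ is finite, and let $I=H(V)+H(V')-H(V,V')$. Let $g>\max(64H_0^2,\,80e^{2I})$ be an integer, and let $\mathcal E$ be an event of probability at least $1-2/g$. Draw an arrow from $v$ to $v'$ if $(V,V')=(v,v')$ for some outcome in $\mathcal E$. Then there is a directed cycle with at most $2g^4$ arrows.
\end{lemma}

\begin{proof}
Suppose not, and put $r=g^4$. Give the arrow from $v$ to $v'$ the mass $\Prob(\mathcal E,V=v,V'=v')$. Keep only the vertices with $q(v)\ge e^{-gH_0}$. Their number $N$ is at most $e^{gH_0}$, and by Markov's inequality the others have total probability at most $1/g$. Give each kept vertex the weight $\omega(v)=q(v)+1/N$, so that the total weight is at most $2$. Put $\zeta=(2N)^{1/r}-1$.

We claim that the graph induced on any non-empty set $S$ of kept vertices can be made acyclic by deleting arrows of total mass at most $\zeta\,\omega(S)\log_{4/3}(N\omega(S))$. This is clear if $S$ is a single vertex. Otherwise let $v$ be a lightest vertex of $S$. The forward and backward balls of radius $r$ about $v$ in $S$ meet only at $v$. So one of them has weight at most $\frac12(\omega(S)+\omega(v))\le\frac34\omega(S)$.

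Say it is the forward ball; the other case is symmetric. Let $B_i$ be the forward ball of radius $i$. Since $\omega(B_0)\ge1/N$ and $\omega(B_r)\le2$, some $i<r$ has $\omega(B_{i+1})\le(1+\zeta)\omega(B_i)$. The arrows from $B_i$ to $S\setminus B_i$ end in $B_{i+1}\setminus B_i$, so their mass is at most $\zeta\omega(B_i)$. Delete them and apply induction to $B_i$ and $S\setminus B_i$. The claim follows because $\log_{4/3}(N\omega(B_i))+1\le\log_{4/3}(N\omega(S))$.

For the set of all kept vertices, the deleted mass is at most
$$2\zeta\log_{4/3}(2N)\le2\cdot\frac{4gH_0}{g^4}\cdot8gH_0\le\frac1g.$$
Order the kept vertices compatibly with the remaining arrows, and put the other vertices after them. Then $V<V'$ with probability at least $1-5/g$.

Let $u(v)=\Prob(V\le v)$ and $Y=u(V')-u(V)$. The mean of $Y$ is zero and its negative part has mean at most $5/g$. So the same bound holds for its positive part, and the event $0<Y\le20/g$ has probability at least $3/4-5/g\ge1/2$. If $V$ and $V'$ were independent, this event would have probability at most $20/g$. As $I$ is the relative entropy of the joint law with respect to $q\otimes q$, we get $I\ge\frac12\log(g/20)-\log2$. This contradicts $g>80e^{2I}$.
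\end{proof}

For $L\ge0$, let $n_\phi(L)$ be the smallest period of a periodic orbit $O$ with $\Delta_\phi(O)\le e^{-\alpha L}$.

\begin{proposition}\label{start}
If some maximizing measure $\mu$ of $\phi\in\B$ gives positive mass to a block, then $n_\phi(L)$ is finite for all $L$, and $\log n_\phi(L)=o(L)$ as $L\to\infty$.
\end{proposition}

\begin{proof}
We work on the block, with the normalized restriction of $\mu$, and ignore null sets. Let $F$ be the $n_*$-th power of the first return map. Its return time $\tau_1\ge n_*$ is integrable. Partition the block according to the value $m$ of $\tau_1$ and the cube containing $x_0$ in a grid of cubes of diameter $e^{-bm}$. This partition $\xi$ satisfies $H(\xi)\le H(\tau_1)+C\,\E\tau_1<\infty$.

Let $J$ be a large integer, and let $V(x)$ be the atom of $\bigvee_{|j|\le J}F^{-j}\xi$ containing $x$. Suppose that $V(x)=V(y)$, and put $d_j=|(F^jx)_0-(F^jy)_0|$. Then $d_j\le1$ for $|j|\le J$, and Lemma \ref{expansive} gives $d_j\le(d_{j-1}+d_{j+1})/4$ for $|j|<J$. Hence $|x_0-y_0|\le2^{-J}$.

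Put $\Phi=F^{2J+1}$ and $V'=V\circ\Phi$. Let $H_n=H(\bigvee_{j=0}^{n-1}F^{-j}\xi)$. Since $H_n/n$ converges,
\begin{equation}\label{information}
H(V)=O(J),\qquad I=2H_{2J+1}-H_{4J+2}=o(J).
\end{equation}
Let $\tau$ be the return time of $\Phi$ and let $w=S_\tau\phi-\tau\beta(\phi)$. As in Lemma \ref{kac}, Kac's formula gives $\E\tau=O(J)$ and $\E w=0$. We regard each $x$ as an arrow from $V(x)$ to $V'(x)$ with value $w(x)$. Put $c=C_*|\phi|_\alpha2^{-\alpha J}$. By Lemma \ref{shadow}, the sum of $w-c$ along any closed path is at most $0$.

By Poincar\'e recurrence, almost every arrow joins two vertices in the same strongly connected component. Fix a base vertex in each component. Let $u(v)$ be the supremum of $\sum(w-c)$ over paths to $v$ from the base vertex of its component. It is finite, since one fixed return path closes up all these paths. Then
$$s=u(V')-u(V)-w+c\ge0\quad\text{almost everywhere}.$$
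The positive and negative parts of $u(V')-u(V)$ have the same mean: truncate $u$, use that $V$ and $V'$ have the same law, and apply monotone convergence. The negative part is integrable because $s\ge0$. Hence $\E s=c$.

Fix $0<\gamma<\alpha/10$ and put $g=\lceil e^{\gamma J}\rceil$. The event $\mathcal E=\{s\le gc,\ \tau\le g\,\E\tau\}$ has probability at least $1-2/g$. By \eqref{information}, Lemma \ref{graph} applies for all large $J$. It gives a cycle of $k\le2g^4$ arrows in $\mathcal E$, along which $\sum w=kc-\sum s\ge kc-kgc$. Lemma \ref{shadow} turns this cycle into a periodic orbit of period at most $2g^5\,\E\tau\le e^{6\gamma J}$ and defect at most $gc\le e^{-\alpha J/2}$. Thus $n_\phi(J/2)\le e^{6\gamma J}$ for all large $J$. As $n_\phi$ is non-decreasing and $\gamma$ is arbitrarily small, the proposition follows.
\end{proof}

\section{Construction of the perturbed potential}

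Fix an admissible set $\Lambda$ and a non-empty bounded open set $\U\subset Z_\Lambda$. By \eqref{goal}, we have to find an element of $\Per$ in $\U$. The following proposition is one step of the construction.

\begin{proposition}\label{step}
There is $t_0$ with the following property. Let $t\ge t_0$ and $L\ge Dt$. Suppose that $\U$ contains the closed ball of radius $4e^{-\alpha t/2}$ about $\psi$, and that $O$ is a periodic orbit of period $n$ with $\Delta_\psi(O)\le e^{-\alpha L}$. Then there are a potential $\psi'$ with
\begin{equation}\label{size}
\|\psi'-\psi\|\le4e^{-\alpha t/2},\qquad0\le\psi-\psi'\le e^{-\alpha(L-t/2)},
\end{equation}
and a periodic orbit $O'$ of period $n'$, such that one of the following holds:
\begin{itemize}
\item[I.] $\Delta_{\psi'}(O')\le e^{-\alpha(L-Dt)}$ and $n'\le\frac34n$;
\item[II.] $\Delta_{\psi'}(O')\le e^{-\alpha(L+t)}$ and $n'\le(1+5\kappa)n$; moreover $n'\le n$ if $n\le t$.
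\end{itemize}
\end{proposition}

The proof runs to the end of Case II. In it, the constant $C$ and the meaning of ``$t$ large'' depend on $f$, $\alpha$, $\Lambda$ and $\U$, but not on $\psi$, $O$ or $L$. Put
$$\rho=e^{t-L},\qquad T=\lceil16t/\chi\rceil,\qquad R=2K^{2T}\rho.$$
For large $t$ we have $\max(t,n_*)\le T\le20t/\chi$, and the definition of $D$ gives
\begin{equation}\label{radius}
Re^{bT}\le2e^{-t}e^{-(L-Dt)}.
\end{equation}
In particular $R\le e^{-bT}$ and $4R\le\delta_*$.

Take a smooth function $h:M\to[0,1]$, with Lipschitz constant at most $3/\rho$, that vanishes on $O$ and equals $1$ at all points at distance at least $\rho$ from $O$. One is obtained by mollifying, in $\R^d$, a piecewise linear function of the distance to $O$. Define
$$\psi'=\psi-e^{-\alpha(L-t/2)}h.$$
Since $\|h\|\le4\rho^{-\alpha}$, the bounds \eqref{size} hold and $\psi'\in\U$. So $\psi'$ has a maximizing measure $\nu$ with $\nu(\Lambda)\ge1-\kappa$. Comparing $\nu$ with $\mu_O$, we get
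$$\beta(\psi)-e^{-\alpha L}\le\int\psi'\,d\mu_O\le\int\psi'\,d\nu\le\beta(\psi)-e^{-\alpha(L-t/2)}\int h\,d\nu.$$
Thus $\int h\,d\nu\le e^{-\alpha t/2}$. It follows that the set
$$A_0=\{x\in\Lambda:\ \sigma^{-T}x\in\Lambda,\ \dist(x_0,O)<\rho,\ \dist(x_{-2T},O)<\rho\}$$
has $\nu(A_0)\ge1-2\kappa-2e^{-\alpha t/2}\ge1-3\kappa$. For $Q\subset O$, put
$$A_Q=\{x\in A_0:\dist(x_0,Q)<\rho\}.$$

Call $p\in O$ \emph{isolated} if all other points of $O$ are at distance more than $R$ from $p$. The remaining points can be divided into \emph{clusters}, each having at least two points and diameter at most $3R$. To see this, take a maximal family of disjoint pairs at distance at most $R$. Every other non-isolated point is within $R$ of one of these pairs, and we attach it to one such pair. Two cases arise:
\begin{itemize}
\item[I.] some cluster $Q$ has $\nu(A_Q)\ge3/(2n)$;
\item[II.] every cluster $Q$ has $\nu(A_Q)<3/(2n)$.
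\end{itemize}

\subsection{Case I}

The points $x_0$ with $x\in A_Q$ lie in a set of diameter at most $3R+2\rho\le4R$. Lemma \ref{kac}, applied to $\psi'$, $\nu$ and $A_Q$, gives a periodic orbit $O'$ with
$$n'\le\tfrac23(1+\kappa)n\le\tfrac34n,\qquad\Delta_{\psi'}(O')\le CR^\alpha.$$
By \eqref{radius}, $CR^\alpha\le e^{-\alpha(L-Dt)}$ for large $t$. This is conclusion I.

\subsection{Case II}

Let $n_1$ be the number of isolated points. There are at most $(n-n_1)/2$ clusters, so
$$\sum_{p\text{ isolated}}\nu(A_{\{p\}})\ge1-3\kappa-\frac{3(n-n_1)}{4n}=\frac14-3\kappa+\frac{3n_1}{4n}.$$
The right side is positive and at least $(1-3\kappa)n_1/n$. Hence there is an isolated point $p$ with $\nu(A_{\{p\}})\ge(1-3\kappa)/n$. Let $y\in\hat M$ be the periodic lift of $O$ with $y_0=p$.

We show that all orbits in $A_{\{p\}}$ are much closer than $\rho$ to $y$ at time $-T$. Let $x\in A_{\{p\}}$, and choose $q\in O$ with $|x_{-2T}-q|<\rho$. Then $|f^{2T}(q)-p|\le(K^{2T}+1)\rho\le R$. As $p$ is isolated, $f^{2T}(q)=p$, and so $q=y_{-2T}$. Moreover $|x_{-T}-y_{-T}|\le K^T\rho\le R\le e^{-bT}$. We may therefore apply Lemma \ref{expansive} at the point $\sigma^{-T}x\in\Lambda$, with $m=m'=T$, and get
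$$|x_{-T}-y_{-T}|\le2\rho\,e^{-\chi T/4}\le2e^{-L-3t}.$$

Now apply Lemma \ref{kac} to $A=\sigma^{-T}A_{\{p\}}\subset\Lambda$ with $\delta=4e^{-L-3t}$. It gives an integer $m$ and a periodic orbit $O'$ such that, for large $t$,
$$n'\le m\le\frac{1+\kappa}{1-3\kappa}\,n\le(1+5\kappa)n,\qquad\Delta_{\psi'}(O')\le Ce^{-\alpha(L+3t)}\le e^{-\alpha(L+t)}.$$

Suppose finally that $n\le t$. Then $m<2n\le2T$. By Lemma \ref{kac} there is $x\in A_{\{p\}}$ with $\sigma^mx\in A_{\{p\}}$, so $|f^m(p)-p|\le(K^m+1)\rho\le R$. As $p$ is isolated, $f^m(p)=p$. Thus $n$ divides $m$, which forces $m=n$ and $n'\le n$. This is conclusion II, and Proposition \ref{step} is proved.\qed

\subsection{The last perturbation}

We now iterate Proposition \ref{step}. Steps of type I worsen the bound on the defect, so they must be rare. We ensure this by starting from an orbit whose period cannot be reduced by much.

\begin{proposition}\label{limit}
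Some $\psi_\infty\in\U$ has a maximizing measure supported on a periodic orbit.
\end{proposition}

\begin{proof}
Fix $\phi\in\U$. For $s_0>0$ put $\bar s_k=s_0(1+\theta)^{(k-1)/2}$, $k\ge0$. Choose $s_0$ so large that
\begin{equation}\label{choice}
\theta\bar s_0\ge t_0,\qquad2\sum_{k\ge0}e^{-\alpha\bar s_k/2}\le1,
\end{equation}
and so that $\U$ contains the closed ball of radius $4\sum_{k\ge0}e^{-\alpha\theta\bar s_k/2}$ about $\phi$.

Since $\phi\in Z_\Lambda$, Proposition \ref{start} says that $n_\phi$ grows subexponentially. So there is $L_*\ge0$ with
\begin{equation}\label{plateau}
n_\phi(L_*+s_0)\le(1+\kappa)\,n_\phi(L_*).
\end{equation}
Let $\psi_0=\phi$, and let $O_0$ be an orbit of period $n_0=n_\phi(L_*+s_0)$ with $\Delta_\phi(O_0)\le e^{-\alpha(L_*+s_0)}$.

We construct potentials $\psi_k$, orbits $O_k$ of period $n_k$, and numbers $s_k$ such that
\begin{equation}\label{induction}
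\Delta_{\psi_k}(O_k)\le e^{-\alpha(L_*+s_k)},\qquad s_k\ge\bar s_k.
\end{equation}
Suppose they have been constructed up to index $k$. Apply Proposition \ref{step} to $\psi_k$ and $O_k$, with $L=L_*+s_k$ and $t=\theta s_k$. Its hypotheses hold by the choice of $s_0$, by \eqref{size} for the earlier steps, and because $Dt=s_k/2$. Call the result $\psi_{k+1}$ and $O_{k+1}$. Put
$$s_{k+1}=s_k/2\ \text{ in case I},\qquad s_{k+1}=(1+\theta)s_k\ \text{ in case II}.$$
The first inequality in \eqref{induction} then holds for $k+1$. We check the second.

By \eqref{size}, $0\le\phi-\psi_{k+1}\le e^{-\alpha L_*}\sum_{j\le k}e^{-\alpha s_j/2}$. Using $s_{k+1}\ge s_k/2$ and \eqref{choice}, we obtain
$$\Delta_\phi(O_{k+1})\le e^{-\alpha L_*}\Big(e^{-\alpha s_k/2}+\sum_{j\le k}e^{-\alpha s_j/2}\Big)\le e^{-\alpha L_*}.$$
Hence $n_{k+1}\ge n_\phi(L_*)\ge n_0/(1+\kappa)$ by \eqref{plateau}. On the other hand, if $i$ of the first $k+1$ steps are of type I, then
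$$n_{k+1}\le(3/4)^i(1+5\kappa)^{k+1}n_0.$$
So $i\log(4/3)\le5\kappa(k+2)$, and $i\le20\kappa(k+2)$. By \eqref{constants},
$$s_{k+1}=2^{-i}(1+\theta)^{k+1-i}s_0\ge4^{-i}(1+\theta)^{k+1}s_0\ge(1+\theta)^{k/2}s_0=\bar s_{k+1}.$$
This completes the induction.

The potentials $\psi_k$ converge in $\B$ to some $\psi_\infty\in\U$. We have $n_k\le(1+5\kappa)^kn_0$ and $1+5\kappa<4^{20\kappa}=(1+\theta)^{1/2}$. Therefore $n_k\le\theta s_k$ for all large $k$, and from then on neither type of step increases the period. So the periods $n_k$ are bounded. Along a subsequence, $\mu_{O_k}$ converges to $\mu_O$ for a periodic orbit $O$. Since $\beta$ is continuous and $s_k\to\infty$, \eqref{induction} gives $\Delta_{\psi_\infty}(O)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\psi_\infty$ and $O$ be as above, and let $h\ge0$ be a smooth function whose zero set is $O$. For small $\eta>0$ the potential $\psi=\psi_\infty-\eta h$ lies in $\U$. Its maximizing measures must be carried by $O$, so $\mu_O$ is the only one. As $\U\subset Z_\Lambda$, we get $\mu_O(\Lambda)>0$, and $O$ is hyperbolic by Lemma \ref{block}. Lemma \ref{lock} now gives $\psi\in\Per$. This proves \eqref{goal}, and with it the theorem.
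\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{entropy}]
By Ruelle's inequality \cite{Ruelle}, an ergodic measure of positive entropy has a positive exponent. A circle map has only one exponent, and the two exponents of a rational map are equal. For a surface diffeomorphism, the inequality for $f^{-1}$ gives a negative exponent as well. So in each case an ergodic measure with a zero exponent has zero entropy. Under either alternative of Theorem \ref{main}, all ergodic maximizing measures thus have zero entropy. By ergodic decomposition, so do all maximizing measures.
\end{proof}

\begin{proof}[Proof of Corollary \ref{allhyp}]
Every potential has an ergodic maximizing measure. Under the first hypothesis (ii) never holds, so the open set $\Per$ is residual. Under the second hypothesis the measures in (ii) are periodic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{vary}]
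Let $\mathcal D$ be the Polish space of $C^r$ maps, or of $C^r$ diffeomorphisms. Consider the triples $(f,\phi,\mu)$, with $f\in\mathcal D$ and $\phi\in C^1(M)$, such that $\mu$ is invariant, ergodic, non-atomic, maximizing and hyperbolic. They form a Borel set. Indeed, the first three conditions define a $G_\delta$ set, and the maximal integral is upper semicontinuous in $(f,\phi)$. The sum of the $j$ largest exponents is the Borel function $\inf_n\frac1n\int\log\|\wedge^jDf^n\|\,d\mu$, and there is a zero exponent exactly when two consecutive sums, for $0\le j\le\dim M$, are finite and equal.

The projection $Y$ of this set to $\mathcal D\times C^1(M)$ is analytic, so it has the Baire property. By Theorem \ref{main}, the section of $Y$ over every $f$ is meager. The Kuratowski--Ulam theorem \cite[8.41]{Kechris} shows that $Y$ is meager, and then that its section over a generic $\phi$ is meager in $\mathcal D$.
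\end{proof}

\makeatletter
{\def\@currentlabel{1}\label{maintheorem}}
\makeatother

\begin{thebibliography}{99}

\bibitem{AT} S. Addas-Zanata and F. A. Tal, Support of maximizing measures for typical $C^0$ dynamics on compact manifolds, \emph{Discrete Contin. Dyn. Syst.} 26 (2010), 795--804.

\bibitem{BGT} T. C. Batista, J. S. Gonschorowski and F. A. Tal, Density of the set of endomorphisms with a maximizing measure supported on a periodic orbit, arXiv:1406.7027.

\bibitem{Berger} P. Berger, Properties of the maximal entropy measure and geometry of H\'enon attractors, \emph{J. Eur. Math. Soc.} 21 (2019), 2233--2299.

\bibitem{Bochi} J. Bochi, Ergodic optimization of Birkhoff averages and Lyapunov exponents, \emph{Proc. Int. Congress of Mathematicians, Rio de Janeiro 2018}, Vol. III.

\bibitem{BQ} X. Bressaud and A. Quas, Rate of approximation of minimizing measures, \emph{Nonlinearity} 20 (2007), 845--853.

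\bibitem{CLR} Y. Cao, S. Luzzatto and I. Rios, Some non-hyperbolic systems with strictly non-zero Lyapunov exponents for all invariant measures: horseshoes with internal tangencies, \emph{Discrete Contin. Dyn. Syst.} 15 (2006), 61--71.

\bibitem{Contreras} G. Contreras, Ground states are generically a periodic orbit, \emph{Invent. Math.} 205 (2016), 383--412.

\bibitem{DF} D. Dragi\v{c}evi\'c and G. Froyland, H\"older continuity of Oseledets splittings for semi-invertible operator cocycles, \emph{Ergodic Theory Dynam. Systems} 38 (2018), 961--981.

\bibitem{FLQ} G. Froyland, S. Lloyd and A. Quas, Coherent structures and isolated spectrum for Perron--Frobenius cocycles, \emph{Ergodic Theory Dynam. Systems} 30 (2010), 729--756.

\bibitem{GSZ} R. Gao, W. Shen and R. Zhang, Typicality of periodic optimization over an expanding circle map, arXiv:2501.10949.

\bibitem{HHJL} Z. Hao, Y. Huang, O. Jenkinson and Z. Li, Joint typical periodic optimization: systems with stable hyperbolicity, arXiv:2605.01550.

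\bibitem{HKL} Z. Hao, I. Koval and Z. Li, Prevalence of the periodicity of maximizing measures, arXiv:2611.34744.

\bibitem{HJXZ1} W. Huang, O. Jenkinson, L. Xu and Y. Zhang, Typical periodic optimization for dynamical systems: symbolic dynamics, arXiv:2603.07224.

\bibitem{HJXZ2} W. Huang, O. Jenkinson, L. Xu and Y. Zhang, Beta-shifts without typical periodic optimization, arXiv:2610.03619.

\bibitem{HLMXZ} W. Huang, Z. Lian, X. Ma, L. Xu and Y. Zhang, Ergodic optimization theory for a class of typical maps, arXiv:1904.01915.

\bibitem{HO} B. R. Hunt and E. Ott, Optimal periodic orbits of chaotic systems, \emph{Phys. Rev. Lett.} 76 (1996), 2254--2257.

\bibitem{Jen06} O. Jenkinson, Ergodic optimization, \emph{Discrete Contin. Dyn. Syst.} 15 (2006), 197--224.

\bibitem{Jen19} O. Jenkinson, Ergodic optimization in dynamical systems, \emph{Ergodic Theory Dynam. Systems} 39 (2019), 2593--2618.

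\bibitem{Katok} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980), 137--173.

\bibitem{Kechris} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{LR} T. Leighton and S. Rao, Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms, \emph{J. ACM} 46 (1999), 787--832.

\bibitem{LZ} Z. Li and Y. Zhang, Ground states and periodic orbits for expanding Thurston maps, \emph{Math. Ann.} 391 (2025).

\bibitem{Mane} R. Ma\~n\'e, A proof of Pesin's formula, \emph{Ergodic Theory Dynam. Systems} 1 (1981), 95--102.

\bibitem{Morris} I. D. Morris, Maximizing measures of generic H\"older functions have zero entropy, \emph{Nonlinearity} 21 (2008), 993--1000.

\bibitem{Ruelle} D. Ruelle, An inequality for the entropy of differentiable maps, \emph{Bol. Soc. Brasil. Mat.} 9 (1978), 83--87.

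\bibitem{YH} G. Yuan and B. R. Hunt, Optimal orbits of hyperbolic systems, \emph{Nonlinearity} 12 (1999), 1207--1224.

\end{thebibliography}

\end{document}
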